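\documentclass[11pt]{article}
\usepackage[margin=2cm]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[hidelinks]{hyperref}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{theorem}{section}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\K}{\mathbb{K}}
\newcommand{\F}{\mathfrak{F}}
\newcommand{\A}{\mathbf{A}}
\newcommand{\LS}{\mathcal{S}}
\newcommand{\LZ}{\mathcal{Z}}
\newcommand{\LU}{\mathcal{U}}
\newcommand{\LP}{\mathcal{P}}
\newcommand{\LL}{\mathcal{L}}
\newcommand{\LD}{\mathcal{D}}
\newcommand{\LQ}{\mathcal{Q}}
\newcommand{\LR}{\mathcal{R}}
\newcommand{\D}{\mathsf{D}}
\newcommand{\ud}{\mathrm{d}}
\newcommand{\SLE}{\mathrm{SLE}}
\newcommand{\Frac}{\operatorname{Frac}}
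\newcommand{\Lie}{\operatorname{Lie}}
\newcommand{\res}[2]{\langle #1,#2\rangle}

\begin{document}

\title{Commutation relation: multiple SLE without assuming conformal invariance}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Dub\'edat's commutation relation says that several Loewner chains can be grown in any order. We show that it also forces the processes to be Loewner chains. Consider $n\ge3$ diffusions with analytic coefficients on a finite-dimensional state space, each carrying noise in its own block of coordinates, of arbitrary dimension. Suppose that they commute and that the coefficients in the commutation relation do not separate variables. We prove that every block is one-dimensional and that, near a generic point, the system is a forward or backward multiple SLE on a compact Riemann surface. The surface, the Loewner equation, conformal invariance, the duality between $\kappa$ and $16/\kappa$, and the Belavin--Polyakov--Zamolodchikov (BPZ) equations are all conclusions. The same argument characterizes the multi-time Loewner energy. The theorem fails for two diffusions.
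\end{abstract}

\tableofcontents

\section{Introduction}

Schramm~\cite{Sch00} derived SLE from two properties expected of a critical planar interface: conformal invariance and the domain Markov property. Several interfaces should have a third property, namely that the order in which they are explored does not matter. Dub\'edat~\cite{Dub07} expressed this as a commutation relation between generators and showed that it leads to the BPZ equations; see also~\cite{BBK05,Gra07}. The resulting classification problem was treated for two radial curves in~\cite{KWW24}, and the solution spaces for any number of radial or chordal curves were determined in~\cite{HW26,CHW26b}.

In these works conformal invariance is an axiom. The curves are Loewner chains from the start, and only their driving processes are unknown. In this article we remove that axiom. We keep the Markov property, with a finite-dimensional state, and the commutation relation, and we recover the conformal structure from them.

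\paragraph*{Chordal BPZ equations.}
Fix $\kappa>0$ and let $\LZ$ be a positive solution, on $\{x_1<\dots<x_n\}$, of
\begin{equation}\label{eq:BPZH}
\frac{\kappa}{2}\partial_i^2\LZ+\sum_{j\ne i}\Big(\frac{2}{x_j-x_i}\partial_j\LZ-\frac{(6-\kappa)/\kappa}{(x_j-x_i)^2}\LZ\Big)=0,\qquad 1\le i\le n.
\end{equation}
For example, $\prod_{i<j}(x_j-x_i)^{2/\kappa}$ gives half-watermelon SLE. While the $i$-th curve grows, the marked points form a diffusion with generator $L_i$, where
\begin{equation}\label{eq:chordal}
L_i=\frac\kappa2\partial_i^2+\kappa(\partial_i\log\LZ)\partial_i+\sum_{j\ne i}\frac{2}{x_j-x_i}\partial_j,\qquad
[L_i,L_j]=\frac{4}{(x_i-x_j)^2}(L_j-L_i).
\end{equation}

\paragraph*{Commuting diffusions.}
Let $M\subset\R^{d_1}\times\dots\times\R^{d_n}\times\R^m$ be open and connected, with $d_i\ge1$ and $m\ge0$. Its points are written $(x_1,\dots,x_n,t)$. We call $x_i$ the $i$-th \emph{tip}. The variable $t$ collects everything else that is needed for the Markov property. Consider generators
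\begin{equation}\label{eq:L}
L_i=\frac12\sum_{a,b=1}^{d_i}\Gamma_i^{ab}\,\partial_{x_i^a}\partial_{x_i^b}+Y_i,\qquad 1\le i\le n,
\end{equation}
where $\Gamma_i$ is positive definite and $Y_i$ is an arbitrary vector field on $M$. All coefficients are real-analytic and may depend on all the variables.

\begin{definition}[Commuting system]\label{def:comm}
The system~\eqref{eq:L} is \emph{commuting} if there are functions $\lambda_{ij}$ such that
\begin{equation}\label{eq:C}
[L_i,L_j]=\lambda_{ij}L_j-\lambda_{ji}L_i,\qquad i\neq j.
\end{equation}
Then $\lambda_{ij}$ depends only on $(x_i,x_j,t)$, see Lemma~\ref{lem:normal}. A function of these variables is \emph{separable} on an open set if it equals there a finite sum $\sum_\alpha u_\alpha(x_i,t)v_\alpha(x_j,t)$ with analytic factors. The system is \emph{non-separable} if no $\lambda_{ij}$ is separable on a non-empty open set. Two systems are \emph{equivalent} if they differ by changes of coordinates $x_j\mapsto\phi_j(x_j,t)$ and time changes $L_j\mapsto\mu_j(x_j,t)L_j$ with $\mu_j>0$.
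\end{definition}

To read~\eqref{eq:C}, run process $i$ for time $\epsilon$ and then process $j$ for time $\epsilon(1-\epsilon\lambda_{ij})$. The relation says that the result is symmetric in $i$ and $j$ up to order $\epsilon^2$. Thus $\lambda_{ij}$ is the rate at which process $i$ changes the clock of process $j$. Separability means that this effect is of mean-field type: it passes through finitely many functions of $x_i$.

\subsection{Rigidity of commuting diffusions}

\paragraph*{Loewner families.}
Let $\LS\to T$ be a holomorphic family of compact connected Riemann surfaces $\Sigma_t$ over a polydisc $T\subset\C^m$ with real center. Suppose that $\LS$ has an anti-holomorphic involution lying over complex conjugation. Objects preserved by the involution are called \emph{real}. For real $t$, the surface $\Sigma_t$ is the double of a possibly non-orientable surface whose boundary is the set of real points. We write $\Theta$ for the tangent sheaf of $\Sigma_t$.

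\begin{definition}[Loewner family]\label{def:family}
A \emph{Loewner family} consists of $\LS$, a finite set of disjoint sections called \emph{spectators}, and a real meromorphic object
\[
\A(x)=V(x,t)\cdot\partial_t+K(x,z,t)\partial_z,\qquad x,z\in\Sigma_t,
\]
which is a quadratic differential in $x$ and a vector field on $\LS$ in $(z,t)$, with the following properties.
\begin{itemize}
\item[(a)] \emph{Loewner equation.} The only poles occur when $x$ is a spectator, and on the diagonal, where
\[
K(x,z,t)=\frac{2}{z-x}+\beta(x,t)+O(z-x).
\]
The vector field $\A(x)$ is tangent to every spectator.
\item[(b)] \emph{Conformal invariance.} Let $\D_t$ be the divisor of spectators and let $N$ bound the orders of the poles along it. Let $\hat T\to T$ be the bundle of \emph{framings}, that is, of local coordinates at the spectators given modulo terms of order $N$. By (a), $\A(x)$ transports framings, so $V(x)$ lifts to a vector $\hat V(x)$ tangent to $\hat T$. These vectors span an integrable distribution, and along each leaf the Kodaira--Spencer map to $H^1(\Sigma_t,\Theta(-N\D_t))$ is bijective.
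\end{itemize}
\end{definition}

For a path $x_s$ of real points, the equations $\dot t_s=V(x_s,t_s)$ and $\dot{\mathfrak g}_s(z)=K(x_s,\mathfrak g_s(z),t_s)$ are the Loewner equation on these surfaces. The map $\mathfrak g_s$ sends $\Sigma_{t_0}$, minus a hull and its mirror image, conformally into $\Sigma_{t_s}$. The space in (b) is the tangent space to the Teichm\"uller space of framed surfaces, so each leaf is locally a copy of that space. The flows stay in their leaf. Hence $t$ is locally a function of the conformal type of the slit surface with its framed spectators.

\begin{definition}[Multiple SLE]\label{def:SLE}
A commuting system with $d_1=\dots=d_n=1$ is a \emph{multiple SLE} if there is a Loewner family for which the following hold. The tips are distinct real points of $\Sigma_t$ other than the spectators, and $x_j$ is the value at the $j$-th tip of one real meromorphic function on $\LS$. Writing $\A(x_i)=V(x_i)\cdot\partial_t+\sum_{j\ne i}K(x_i,x_j)\partial_j$, we have
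\begin{equation}\label{eq:SLE}
\kappa_iL_i=\frac{\kappa_i}{2}\partial_i^2+\big(\beta(x_i)+\kappa_i\partial_i\log\LZ\big)\partial_i+\A(x_i).
\end{equation}
The $\kappa_i=\kappa_i(t)$ are non-zero and constant along the flows, and for all $i,j$,
\begin{equation}\label{eq:duality}
\kappa_i=\kappa_j\qquad\text{or}\qquad\kappa_i\kappa_j=16.
\end{equation}
The positive function $\LZ$ solves the BPZ equations
\begin{equation}\label{eq:BPZ}
\frac{\kappa_i}{2}\partial_i^2\LZ+\beta(x_i)\partial_i\LZ+\A(x_i)\LZ+\Big(\sum_{j\ne i}\frac{6-\kappa_j}{2\kappa_j}\partial_jK(x_i,x_j)+e_i(x_i)\Big)\LZ=0,
\end{equation}
where each $e_i$ is a meromorphic function on $\LS$.
\end{definition}

If $\kappa_i>0$, the hull grown by~\eqref{eq:SLE} is locally absolutely continuous with respect to $\SLE_{\kappa_i}$, by the usual change of coordinates~\cite[Section~5]{LSW03} and Girsanov's theorem. Negative $\kappa_i$ gives backward SLE, whose commutation is studied in~\cite{RZ13,Kos19}. In~\eqref{eq:chordal}, the surface is the sphere with one spectator at $\infty$. For multi-radial SLE it is the sphere with spectators $0$ and $\infty$. For SLE on general Riemann surfaces, see~\cite{FK04,KS07,Dub15}.

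\begin{theorem}\label{thm:main}
Fix $n\ge3$ and a non-separable commuting system. Then $d_1=\dots=d_n=1$, and near every point of a dense open subset of $M$ the system is equivalent to a multiple SLE. Conversely, every multiple SLE is non-separable.
\end{theorem}

No singularity, symmetry or complex structure is assumed, and the $n$ processes need not resemble each other. The first assertion shows that this class contains no analogue of multiple SLE whose tips diffuse in dimension two or more, as they would on the boundary of a three-dimensional domain. The theorem is local and uses analytic coefficients. We do not classify separable systems.

When the interaction is assumed to be the Loewner one, \eqref{eq:duality} and~\eqref{eq:BPZ} are due to~\cite{Dub07,Gra07}, and Section~\ref{sec:BPZ} follows that computation. The first-order part of~\eqref{eq:C} is a form of the Gibbons--Tsarev equations~\cite{GT99}. Odesskii and Sokolov~\cite{OS10} observed that the known solutions correspond to algebraic curves, and Odesskii~\cite{Ode16} constructed solutions in every genus. In~\cite{Ode16}, a single kernel with a simple pole on the diagonal is part of the definition. Here the kernels are unrelated at the start and there is no diagonal.

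\medbreak
The proof of Theorem~\ref{thm:main} rests on two observations.
\begin{itemize}
\item A third process supplies infinitely many vector fields that preserve the interaction between two given tips, up to separable terms. A kernel with so many symmetries must have a pole. Comparing weights along the pole excludes $d_i=2$, and Liouville's theorem excludes $d_i\ge3$.
\item When $d_i=1$, ratios of these symmetries generate the function field of an algebraic curve, and the pole is its diagonal. This step is in the spirit of the theorems of Burchnall--Chaundy~\cite{BC23} and of Liv\v{s}ic (see~\cite{Vin98}), which attach a curve to commuting operators. We do not use those theorems.
\end{itemize}
The remaining properties are then read off from the poles of the commutation relation on this curve.

\subsection{Rigidity of multi-time Loewner energy}

Chen, Huang and Wu~\cite{CHW26a} proved that the multi-time Loewner energy is the large deviation rate function of half-watermelon SLE and of multi-radial SLE. Our argument also applies at the level of rate functions. If the noise in~\eqref{eq:L} is small, the Freidlin--Wentzell energy of process $i$ is the Legendre transform of
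\[
H_i=\tfrac12\Gamma_i(\xi_i,\xi_i)+Y_i\cdot\xi,\qquad \xi\in T^*M,
\]
where $\xi_i$ is the component of $\xi$ dual to $x_i$. The small-noise limit of~\eqref{eq:C} is
\begin{equation}\label{eq:P}
\{H_i,H_j\}=\lambda_{ij}H_j-\lambda_{ji}H_i,
\end{equation}
with the sign convention $\{Y\cdot\xi,Y'\cdot\xi\}=[Y,Y']\cdot\xi$. Non-separability and equivalence are defined as before.

\begin{theorem}\label{thm:energy}
Fix $n\ge3$ and a non-separable system satisfying~\eqref{eq:P}. Then $d_1=\dots=d_n=1$. Near every point of a dense open subset of $M$, there is a Loewner family such that, up to equivalence,
\[
\Gamma_i=1,\qquad \kappa Y_i=\big(\beta(x_i)-\partial_i\LU\big)\partial_i+\A(x_i).
\]
Here $\kappa=\kappa(t)\neq0$ is independent of $i$ and constant along the flows. For some meromorphic functions $e_i$ on $\LS$, the function $\LU$ solves the semi-classical BPZ equations
\begin{equation}\label{eq:scBPZ}
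\tfrac12(\partial_i\LU)^2-\beta(x_i)\partial_i\LU-\A(x_i)\LU+3\sum_{j\ne i}\partial_jK(x_i,x_j)+e_i(x_i)=0.
\end{equation}
\end{theorem}

For $\kappa>0$, the energy of process $i$ in capacity time $\tau$ is therefore $\frac1{2\kappa}\int(\dot x_i-\beta(x_i)+\partial_i\LU)^2\ud\tau$. With $\kappa=1$, $K=2/(z-x)$ and $\LU=-2\sum_{i<j}\log(x_j-x_i)$, this is the increment of the multi-time chordal Loewner energy, see~\cite[Sections~4.1 and~4.5]{CHW26a}.

\subsection{Genus bound and sharpness}

The dimension of the state space limits the topology. Without extra variables, only the sphere occurs.

\begin{proposition}\label{prop:genus}
In Theorems~\ref{thm:main} and~\ref{thm:energy}, let $\mathsf g$ be the genus of $\Sigma_t$. Then $m\ge3\mathsf g-3$, and $m\ge1$ if $\mathsf g=1$. If $m=0$, then the coordinates can be chosen so that
\[
K(x,z)=\frac{2}{z-x}+q_0(x)+q_1(x)z+q_2(x)z^2
\]
with real rational functions $q_0,q_1,q_2$. This is the Loewner equation of the half-plane with a moving M\"obius normalization.
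\end{proposition}

Non-separability cannot be dropped, since operators with constant coefficients commute in every dimension. The assumption $n\ge3$ is also necessary.

\begin{proposition}\label{prop:two}
For every analytic function $\alpha$, the operators
\[
L_i=\tfrac12\partial_i^2+\alpha(x_2-x_1)(\partial_2-\partial_1),\qquad i=1,2,
\]
form a commuting system on $\R^2$. For $\alpha(u)=e^{u^2}$ it is non-separable and nowhere equivalent to a multiple SLE.
\end{proposition}

This flexibility has a classical source: for $n=2$ and $m=0$, the equations $L_1u=L_2u=0$ are Wilczynski's equations for a surface in projective space, see~\cite{Fer99}.

\paragraph*{Outline.}
Section~\ref{sec:pre} contains the normal form and the algebraic tools. Section~\ref{sec:dim} shows that the tips are one-dimensional. Section~\ref{sec:curve} constructs the Riemann surface, and Section~\ref{sec:Loewner} proves the Loewner equation and conformal invariance. Section~\ref{sec:BPZ} derives the BPZ equations and completes the proofs of the results stated above.

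\section{Preliminaries}\label{sec:pre}

We treat both theorems at once, with $\hbar=1$ for~\eqref{eq:C} and $\hbar=0$ for~\eqref{eq:P}. We work in a small product neighborhood of an arbitrary base point of $M$. To \emph{move the base point} means to replace it by an arbitrarily close point outside a proper analytic subset, and to shrink the neighborhood. This will happen finitely many times, which accounts for the dense open subset in the theorems.

\subsection{Normal form}

Write $\partial_j$ for the gradient in $x_j$ and
\[
Y_i=b_i\cdot\partial_i+A_i,\qquad A_i=V_i\cdot\partial_t+\sum_{j\ne i}a_{ij}\cdot\partial_j .
\]

\begin{lemma}\label{lem:normal}
Assume~\eqref{eq:C} or~\eqref{eq:P}.
\begin{itemize}
\item[(1)] $\Gamma_i$ and $V_i$ depend only on $(x_i,t)$, while $a_{ij}$ and $\lambda_{ij}$ depend only on $(x_i,x_j,t)$. Viewing $\Gamma_j$ as a contravariant tensor in $x_j$, we have
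\begin{equation}\label{eq:Killing}
V_i\cdot\partial_t\Gamma_j+\Lie_{a_{ij}}\Gamma_j=\lambda_{ij}\Gamma_j .
\end{equation}
\item[(2)] For distinct $i,j,k$ and every function $\varphi(x_k,t)$,
\begin{equation}\label{eq:GT}
(A_i-\lambda_{ij})A_j\varphi=(A_j-\lambda_{ji})A_i\varphi .
\end{equation}
\item[(3)] If $d_i=1$ and $\Gamma_i=1$ for all $i$, then $\lambda_{ij}=-2\partial_ja_{ij}$. Moreover $b_i=\partial_iS$ for one function $S$, and
\begin{equation}\label{eq:drift}
\partial_j\Big(\frac\hbar2\partial_i^2S+\frac12(\partial_iS)^2+A_iS\Big)=\frac\hbar2\partial_j^2a_{ij}+(A_j+2\partial_ia_{ji})a_{ij},\qquad j\ne i.
\end{equation}
\end{itemize}
\end{lemma}

\begin{proof}
Put $E_i=\frac12\Gamma_i(\xi_i,\xi_i)$. The terms of order three give $\{E_i,E_j\}=0$. The parts of bidegree $(1,2)$ and $(2,1)$ in $(\xi_i,\xi_j)$ vanish separately, so $\partial_i\Gamma_j=0$ for $i\ne j$. The second-order parts of $L_i$ and $L_j$ therefore commute, and in both settings the terms of order two give
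\[
\{Y_i\cdot\xi,E_j\}-\{Y_j\cdot\xi,E_i\}=\lambda_{ij}E_j-\lambda_{ji}E_i,\qquad
\{Y_i\cdot\xi,E_j\}=Y_iE_j-\Gamma_j\big(\xi_j,\partial_j(Y_i\cdot\xi)\big).
\]
The products of $\xi_j$ with momenta dual to $t$ or to $x_k$, $k\ne i,j$, give $\partial_jV_i=0$ and $\partial_ja_{ik}=0$. The terms quadratic in $\xi_j$ give~\eqref{eq:Killing}. This proves (1). In the setting of (3), equation~\eqref{eq:Killing} reads $\lambda_{ij}=-2\partial_ja_{ij}$, and the terms in $\xi_i\xi_j$ give $\partial_ib_j=\partial_jb_i$.

The terms of order one give
\[
\hbar(\Delta_iY_j-\Delta_jY_i)+[Y_i,Y_j]=\lambda_{ij}Y_j-\lambda_{ji}Y_i,
\]
where $\Delta_i=L_i-Y_i$ acts on the coefficients. Applying this to $\varphi$ gives~\eqref{eq:GT}. In the setting of (3), applying it to $x_j$ gives
\[
\frac\hbar2\partial_i^2b_j+b_i\partial_ib_j+A_ib_j+b_j\partial_ja_{ij}=\frac\hbar2\partial_j^2a_{ij}+(A_j+2\partial_ia_{ji})a_{ij},
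\]
which is~\eqref{eq:drift}.
\end{proof}

Equivalence preserves~\eqref{eq:C} and~\eqref{eq:P}, because $[L_i,\mu_j]=\{H_i,\mu_j\}=A_i\mu_j$ is a function for $\mu_j=\mu_j(x_j,t)$. When $d_j=1$, a change of the coordinate $x_j$ makes $\Gamma_j=1$. In the setting of (3), $\lambda_{ij}$ is separable if and only if $a_{ij}$ is.

\begin{remark}
For one-dimensional noise the product structure of $M$ is not an assumption. Suppose $L_i=\frac12X_i^2+Y_i$ on a manifold, with pointwise independent vector fields $X_i$. The terms of order three in~\eqref{eq:C} give $[X_i,X_j]=0$, so there are local coordinates with $X_i=\partial_i$.
\end{remark}

\subsection{Separable functions and residues}

Let $\K$, $\F_j$ and $\F_{jk}$ be the fields of germs at the base point of meromorphic functions of $t$, of $(x_j,t)$ and of $(x_j,x_k,t)$, respectively. Their coefficients are real, except in Section~\ref{sec:dim}, where they are complex. Tensor products are over $\K$. Let $R_{jk}\subset\F_{jk}$ be the ring of finite sums of products $uv$ with $u\in\F_j$ and $v\in\F_k$. Its elements are separable on an open set.

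\begin{lemma}\label{lem:simple}
A non-zero ideal of $\F_j\otimes\F_k$ which is stable under the $x_j$-derivatives is the whole ring. In particular $R_{jk}=\F_j\otimes\F_k$.
\end{lemma}

\begin{proof}
Take a non-zero element $\sum_\alpha u_\alpha\otimes v_\alpha$ of the ideal with the fewest terms, normalized so that $u_1=1$. Its $x_j$-derivatives have fewer terms and so vanish. The $v_\alpha$ are independent over $\K$, hence all $u_\alpha\in\K$, and the element is a unit. For the last claim, apply this to the kernel of the map to $\F_{jk}$.
\end{proof}

\paragraph*{Residues.}
Suppose $d_j=d_k=1$. Let $\Lambda_j$ be the field of formal Laurent series in $x_j$ at the base point, with coefficients in $\K$. Every meromorphic germ $\varphi$ has a Laurent expansion in $x_j$ whose coefficients are germs in the other variables. In particular $\F_j\subset\Lambda_j$. For $\omega\in\Lambda_j$, let $\res\omega\varphi$ be the residue of $\omega\varphi$ in $x_j$. This is linear over the functions of the other variables and commutes with $\partial_k$ for $k\neq j$. Any finitely many $\K$-independent elements of $\F_j$ have a dual family in $\Lambda_j$.

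\begin{lemma}\label{lem:residue}
A germ $\varphi\in\F_{jk}$ lies in $R_{jk}$ if and only if the residues $\res\omega\varphi$, $\omega\in\Lambda_j$, span a finite-dimensional space over $\K$.
\end{lemma}

\begin{proof}
Necessity is clear. Conversely, if $v_1,\dots,v_l$ is a basis of the span, then $\varphi=\sum u_\alpha v_\alpha$ with $u_\alpha\in\Lambda_j$. Differentiate $l-1$ times in $x_k$. The Wronskian of the $v_\alpha$ is non-zero, so Cramer's rule gives $u_\alpha\in\F_{jk}$. Since $\partial_ku_\alpha=0$, we get $u_\alpha\in\F_j$.
\end{proof}

\subsection{Elimination}

Fix $j\ne k$ and write $R=R_{jk}$. Let $z_1,\dots,z_l$ be the scalar coordinates of $x_j$ and $x_k$; in this subsection $\partial_s$ denotes $\partial/\partial z_s$. A set $\LP$ of tuples $P=(P_1,\dots,P_l)$ is \emph{large} if each $P_s$ is a meromorphic function of $(z_s,t)$ and, for each $s$, the $P_s$ span an infinite-dimensional space over $\K$.

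Let $\mathfrak k$ be a field which is an $R$-algebra. We call an index $s$ \emph{free} in $\mathfrak k$ if, for every $s'\ne s$, there are a derivation $\delta$ of $\mathfrak k$ and elements $c_r\in\mathfrak k$ with $c_s=1$ and $c_{s'}=0$, such that $\delta$ acts as $c_r\partial_r$ on functions of $(z_r,t)$ for each $r$. In $\F_{jk}$ every index is free. The next lemma is Abel's method of elimination, see~\cite{PP11}.

\begin{lemma}\label{lem:elim}
Let $\LP$ be large. Suppose that a finite relation $\sum_{r,p}\mu_{r,p}\,\partial_r^pP_r=0$, with coefficients in $\mathfrak k$, holds for all $P\in\LP$. If $s$ is free, then $\mu_{s,p}=0$ for all $p$.
\end{lemma}

\begin{proof}
Suppose not. Take $s'\ne s$ and the corresponding $\delta$, and apply to the relation a monic operator in $\mathfrak k[\delta]$ that kills all $\mu_{s',p}$. The derivatives of $P_{s'}$ are constants for $\delta$, so the index $s'$ disappears. No new index appears, and the coefficient of the highest derivative of $P_s$ is unchanged. Repeating this gives a non-trivial linear differential equation for $P_s$ alone, of some order $p$. The Wronskian of any $p+1$ of the $P_s$ then vanishes, which contradicts largeness.
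\end{proof}

\begin{lemma}\label{lem:ratio}
Let $\LP$ be large, let $w_1,\dots,w_l$ be numbers which are not all zero, and let $a\in\F_{jk}$ satisfy
\begin{equation}\label{eq:weights}
\sum_{s=1}^l\big(P_s\partial_s+w_sP_s'\big)a\in R\qquad\text{for all }P\in\LP,
\end{equation}
where $P_s'=\partial_sP_s$. Then $\rho a\in R$ for some non-zero $\rho\in R$.
\end{lemma}

\begin{proof}
By Lemma~\ref{lem:elim}, the vectors $(P_1,\dots,P_l,\sum_sw_sP'_s)$ span $\F_{jk}^{l+1}$. Let $\rho$ be the determinant of a basis chosen among them, and apply Cramer's rule to~\eqref{eq:weights}.
\end{proof}

\section{Dimension of the tips}\label{sec:dim}

From now until the end of Section~\ref{subsec:proofs}, we assume that $n\ge3$ and that the system is non-separable. This section proves the first assertion of the two theorems.

\begin{proposition}\label{prop:dim}
We have $d_j=1$ for all $j$.
\end{proposition}

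The main case is $d_j=2$, which is excluded by the lemma in Section~\ref{subsec:weights}. We will freeze $t$, so in this section $\K=\C$.

\subsection{Weights along a pole}\label{subsec:weights}

\begin{lemma}\label{lem:weights}
In Lemma~\ref{lem:ratio}, suppose that $a\notin R$. Then at most two of the $w_s$ are non-zero.
\end{lemma}

\begin{proof}
First, we localize along a pole of $a$. By Lemma~\ref{lem:ratio}, $a\in\Frac(R_0)$, where $R_0$ is the tensor product of finitely generated subfields of $\F_j$ and $\F_k$. The ring $R_0$ is a localization of a smooth $\C$-algebra, so it is a regular noetherian domain. Since $a\notin R_0$, there is a prime $\mathfrak p_0$ of height one such that $a=u\gamma^{-e}$, where $e\ge1$, $\gamma$ is a uniformizer and $u$ is a unit of $(R_0)_{\mathfrak p_0}$.

The ring $R$ is free over $R_0$. The quotient $R/\mathfrak p_0R$ is reduced, because it is obtained from $R_0/\mathfrak p_0$ by extensions of scalars between fields of characteristic zero. Let $\mathfrak p$ be a minimal prime over $\mathfrak p_0R$. By flatness it lies over $\mathfrak p_0$, and by reducedness the local ring $O=R_{\mathfrak p}$ has maximal ideal $\gamma O$. Put $\mathfrak k=O/\gamma O$. The derivations $\partial_s$ preserve $O$.

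Next, write $P=\sum P_s\partial_s$ and multiply~\eqref{eq:weights} by $\gamma^e/u$. We obtain $P\gamma\in\gamma O$ and
\begin{equation}\label{eq:tworel}
\sum_sP_s\,\partial_s\gamma=0,\qquad \frac{Pu}{u}-e\,\frac{P\gamma}{\gamma}+\sum_sw_sP_s'=0\qquad\text{in }\mathfrak k.
\end{equation}
Let $I$ be the set of $s$ with $\partial_s\gamma\ne0$ in $\mathfrak k$. Each $s\notin I$ is free in $\mathfrak k$, since $\partial_s$ descends to $\mathfrak k$. If $|I|\ge3$, each $s\in I$ is also free: given $s'$, choose $r\in I\setminus\{s,s'\}$ and use $\delta=\partial_s-(\partial_s\gamma/\partial_r\gamma)\partial_r$. The first relation in~\eqref{eq:tworel} would then contradict Lemma~\ref{lem:elim}. Thus $|I|\le2$.

Finally, we express $P\gamma/\gamma$ in $\mathfrak k$. If $I$ is empty, it equals $\sum_sP_s(\partial_s\gamma/\gamma)$. If $r\in I$, it equals
\[
\frac{\partial_r(P\gamma)}{\partial_r\gamma}=P_r'+\sum_sP_s\frac{\partial_r\partial_s\gamma}{\partial_r\gamma}.
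\]
In both cases, for $s\notin I$, the coefficient of $P_s'$ in the second relation of~\eqref{eq:tworel} is $w_s$. Lemma~\ref{lem:elim} gives $w_s=0$ for all $s\notin I$.
\end{proof}

\subsection{Proof of Proposition~\ref{prop:dim}}

The kernel $\lambda_{ij}(\cdot,\cdot,t)$ has rank at most $p$ exactly when all minors $\det(\lambda_{ij}(x^\alpha,y^\beta,t))$ of size $p+1$ vanish. If this held for all $t$, a non-zero minor of maximal size would show that $\lambda_{ij}$ is separable on an open set. So it holds only on a proper analytic set of $t$. By Baire's theorem we can fix $t$ such that all $\lambda_{ij}$ have infinite rank. By~\eqref{eq:Killing}, so do all $a_{ij}$.

Fix $i$, and let $\ell$ range over the finite linear combinations of point evaluations in $x_i$ with $\ell(V_i)=0$. This condition has finite codimension. Put $P_j=\ell(a_{ij})$. By~\eqref{eq:Killing},
\[
\Lie_{P_j}\Gamma_j=\ell(\lambda_{ij})\Gamma_j .
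\]
Thus the $P_j$ form an infinite-dimensional space of conformal Killing fields. In dimension $d\ge3$ such a space has dimension at most $(d+1)(d+2)/2$, by the Riemannian form of Liouville's theorem. Hence all $d_j\le2$.

Suppose $d_j=2$, and choose $i,k$ with $i,j,k$ distinct. Apply $\ell$ to~\eqref{eq:GT}, with $\varphi$ running over the coordinates of $x_k$. Each term on the right, other than $a_{jk}\cdot\partial_ka_{ik}$, is a product of a function of $(x_i,x_j)$ and a function of $(x_i,x_k)$. So, componentwise,
\begin{equation}\label{eq:fixedt}
\big(P_j-\ell(\lambda_{ij})\big)a_{jk}+[P_k,a_{jk}]\in R_{jk}.
\end{equation}
Take an analytic isothermal coordinate $z_1$ for $\Gamma_j$, put $z_2=\bar z_1$, and write $\Gamma_j$ as $e^\sigma$ times the flat tensor. Then $P_j=Q_1(z_1)\partial_{z_1}+Q_2(z_2)\partial_{z_2}$ and $\ell(\lambda_{ij})=P_j\sigma-Q_1'-Q_2'$. If $d_k=1$, put $z_3=x_k$. If $d_k=2$, take an isothermal coordinate $z_3$ and put $z_4=\bar z_3$. Write $Q_3$ and, if present, $Q_4$ for the components of $P_k$.

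The tuples $Q$ form a large set. Let $a$ be the $\partial_{z_3}$-component of $e^{-\sigma}a_{jk}$. It has infinite rank, since the $\partial_{z_4}$-component is its conjugate. Now~\eqref{eq:fixedt} is~\eqref{eq:weights} with weights $(1,1,-1)$ or $(1,1,-1,0)$. This contradicts Lemma~\ref{lem:weights}. \qed

\section{Construction of the Riemann surface}\label{sec:curve}

We now have $d_j=1$, and we normalize $\Gamma_j=1$. Non-separability gives $a_{ij}\notin R_{ij}$ at every base point. In this section we place all the tips on one algebraic curve.

\begin{proposition}\label{prop:curve}
After moving the base point and passing to an equivalent system with $\Gamma_j=1$, the following holds. There is a family $\LS\to T$ of compact connected Riemann surfaces, with a real structure, and a field $G=\K(f,\zeta)$ of real meromorphic functions on $\LS$, finite over $\K(f)$. The tips are distinct real points of $\Sigma_t$, with local coordinate $x_j=f$. For all $j\ne i$ we have $a_{ij}=K_i(x_i,x_j)$, where
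\begin{equation}\label{eq:Ki}
K_i(x_i,z)\in r_i\,C(x_i,z)+\F_i\otimes G,\qquad 0\ne r_i\in\F_i .
\end{equation}
Here $C\in\Frac(G\otimes G)$ has the expansion $1/(z-x)+O(1)$ along the diagonal. Its other poles lie on divisors defined by $(x,t)$ alone or by $(z,t)$ alone.
\end{proposition}

In Section~\ref{subsec:kernel} we attach a function field to a single kernel. In Section~\ref{subsec:common} we show that all these fields coincide. The proposition follows in Section~\ref{subsec:curveproof}.

\subsection{Kernels with many symmetries}\label{subsec:kernel}

Fix $j\ne k$, write $R=R_{jk}$, and let $a\in\F_{jk}\setminus R$. A \emph{symmetry} of $a$ is a derivation $P=v\cdot\partial_t+P_j\partial_j+P_k\partial_k$, with $v\in\K^m$, $P_j\in\F_j$ and $P_k\in\F_k$, such that
\[
\LL_Pa:=(P+2P_j'-P_k')a\in R .
\]
It is \emph{vertical} if $v=0$. Vertical symmetries form a Lie algebra over $\K$, because $\LL_P$ preserves $R$ and $[\LL_P,\LL_Q]=\LL_{[P,Q]}$. Define
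\[
F(a)=\{(f_j,f_k)\in\F_j\times\F_k:\ (f_j-f_k)a\in R\}.
\]

\begin{lemma}\label{lem:kernel}
Suppose that the vertical symmetries of $a$ form a large set.
\begin{itemize}
\item[(1)] $F(a)$ is a field, both of its projections are injective, and it is stable under every symmetry.
\item[(2)] If $P,Q$ are vertical symmetries and $Q_jQ_k\ne0$, then $(P_j/Q_j,P_k/Q_k)\in F(a)$.
\item[(3)] $F(a)\ne\K$, and $F(a)$ is a finite extension of $\K(f)$ for every $f\in F(a)\setminus\K$.
\end{itemize}
\end{lemma}

\begin{proof}
Let $J=\{\rho\in R:\rho a\in R\}$. This ideal is proper because $a\notin R$, and non-zero by Lemma~\ref{lem:ratio}. It is stable under every symmetry $P$, since for $\rho\in J$,
\[
(P\rho)a=\LL_P(\rho a)-\rho\,\LL_Pa\in R .
\]
The fields $\F_j$ and $\F_k$ embed in $R/J$, and $F(a)$ is their intersection there. This proves (1).

For (2), fix $Q$ and let $\mathcal E$ be the set of pairs $f=(f_j,f_k)$ such that $fQ=f_jQ_j\partial_j+f_kQ_k\partial_k$ is a symmetry. Put $\dot f=(Q_jf_j',Q_kf_k')$. Since $[Q,fQ]=\dot fQ$, the set $\mathcal E$ is stable under $f\mapsto\dot f$. With $\nabla=Q_j\partial_j+2Q_j'$, we compute
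\[
\LL_{fQ}a-f_k\LL_Qa=(f_j-f_k)\nabla a+(2\dot f_j-\dot f_k)a=\nabla\big((f_j-f_k)a\big)+(\dot f_j-\dot f_k)a .
\]
The left side lies in $R$. Hence the $R$-module
\[
\mathcal N=R+\sum_{f\in\mathcal E}R\,(f_j-f_k)a
\]
is stable under $\partial_j$. The ideal $\{\rho\in R:\rho\,\mathcal N\subset R\}$ is then stable under $\partial_j$ as well, and it contains $J\neq 0$. By Lemma~\ref{lem:simple} it contains $1$. So $\mathcal E\subset F(a)$.

For (3), largeness provides a $Q$ with $Q_jQ_k\ne0$ and a $P$ with $P_j/Q_j\notin\K$. Thus $F(a)\ne\K$. Take any $f\in F(a)\setminus\K$. It is transcendental over $\K$, since an element algebraic over $\K$ has zero derivative. Let $\bar\rho$ be the class of $(f_j-f_k)a$ in
\[
R/(f_j-f_k)R=\F_j\otimes_{\K(f)}\F_k .
\]
It is non-zero because $a\notin R$. Let $U\subset\F_j$ be the smallest $\K(f)$-subspace with $\bar\rho\in U\otimes_{\K(f)}\F_k$. It is non-zero and finite-dimensional. For non-zero $g\in F(a)$ we have $(g_j-g_k)\bar\rho=0$. The subspace attached to $g_j\bar\rho$ is $g_jU$, and the one attached to $g_k\bar\rho$ is $U$. So $g_jU=U$. Thus $U$ is a vector space over $F(a)$, and $[F(a):\K(f)]\le\dim_{\K(f)}U$.
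\end{proof}

\subsection{A common function field}\label{subsec:common}

For $\omega\in\Lambda_i$, put
\[
P^\omega=\res\omega{V_i}\cdot\partial_t+\sum_{j\ne i}\res\omega{a_{ij}}\partial_j,\qquad \Lambda_i^0=\{\omega\in\Lambda_i:\res\omega{V_i}=0\}.
\]
The subspace $\Lambda^0_i$ has finite codimension. For $\varphi=x_k$, equation~\eqref{eq:GT} reads
\begin{equation}\label{eq:GTk}
\big(A_i+2\partial_ja_{ij}-\partial_ka_{ik}\big)a_{jk}=V_j\cdot\partial_ta_{ik}+a_{ji}\partial_ia_{ik}+2(\partial_ia_{ji})a_{ik}.
\end{equation}
Each term on the right is a function of $(x_i,x_j,t)$ times a function of $(x_i,x_k,t)$, so its residues in $x_i$ lie in $R_{jk}$. Therefore $P^\omega$ is a symmetry of $a_{jk}$ whenever $i,j,k$ are distinct. It is vertical for $\omega\in\Lambda^0_i$, and these vertical symmetries form a large set by Lemma~\ref{lem:residue}. As $n\ge3$, Lemma~\ref{lem:kernel} applies to every $a_{jk}$.

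\begin{lemma}\label{lem:common}
There are a field $G\supset\K$ and $\K$-embeddings $G\to\F_j$, $g\mapsto g_j$, such that $F(a_{jk})=\{(g_j,g_k):g\in G\}$ for all $j\ne k$.
\end{lemma}

\begin{proof}
Call $\omega\in\Lambda_j^0$ \emph{admissible} if $\res\omega{a_{jk}}\ne0$ for all $k\ne j$. By Lemma~\ref{lem:residue}, every subspace of finite codimension contains admissible elements, since it is not a finite union of proper subspaces. Let $\LR_j$ be the set of tuples
\[
\big(\res{\omega'}{a_{jk}}/\res\omega{a_{jk}}\big)_{k\ne j},\qquad \omega'\in\Lambda^0_j,\quad\omega\text{ admissible}.
\]
We use two facts.
\begin{itemize}
\item[(i)] For distinct $i,k\ne j$, the entries $(i,k)$ of a tuple in $\LR_j$ form an element of $F(a_{ik})$. This is Lemma~\ref{lem:kernel}~(2).
\item[(ii)] Suppose $(g,g_k)\in F(a_{jk})$ for $k$ in a set $I$, with the same $g\in\F_j$. Then some tuple in $\LR_j$ has entry $g_k$ for every $k\in I$. Indeed, the conditions $g\omega\in\Lambda_j^0$ and $\res\omega{(g-g_k)a_{jk}}=0$, $k\in I$, have finite codimension. For an admissible $\omega$ satisfying them, $\res{g\omega}{a_{jk}}=g_k\res\omega{a_{jk}}$.
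\end{itemize}
Let $G_{jk}\subset\F_k$ be the second projection of $F(a_{jk})$. By (ii) and (i), for distinct $i,j,k$,
\[
G_{jk}\subset\{k\text{-th entries of }\LR_j\}\subset G_{ik}.
\]
Exchanging $i$ and $j$, all three sets equal one field $G_k$. The second projection of $F(a_{ik})$ is injective, so $F(a_{ik})$ is exactly the set of entries $(i,k)$ of $\LR_j$. Hence it is the graph of an isomorphism $\theta_{ik}:G_i\to G_k$, and $\theta_{ki}=\theta_{ik}^{-1}$. For $g\in G_j$, apply (ii) with $I=\{i,k\}$ and then (i). This gives $\theta_{ik}\theta_{ji}=\theta_{jk}$, so the isomorphisms are compatible.
\end{proof}

\subsection{Proof of Proposition~\ref{prop:curve}}\label{subsec:curveproof}

Fix any $f\in G\setminus\K$. By Lemma~\ref{lem:kernel}~(3), $G=\K(f,\zeta)$ for some $\zeta$. Let $\Phi(f,Y)\in\K(f)[Y]$ be its monic minimal polynomial.

First, we describe $A_if_j$. By Lemma~\ref{lem:kernel}~(1), for each $\omega\in\Lambda_i$ there is an element $P^\omega f\in G$, independent of $j\neq i$, whose image in $\F_j$ is $\res\omega{A_if_j}$. For $g\in G$, the function $(g_j-g_i)A_if_j$ lies in $R_{ij}$. Its residue against $\omega$ is the image of $gP^\omega f-P^{g_i\omega}f\in G$. Testing against a dual family shows that this function comes from an element of $\F_i\otimes G$ which does not depend on $j$. So there is $K_i\in\Frac(\F_i\otimes G)$, with image $A_if_j$ in $\F_{ij}$ for all $j\ne i$, such that
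\[
(f-f_i)K_i\in\F_i\otimes G,\qquad(\zeta-\zeta_i)K_i\in\F_i\otimes G .
\]

Next, we identify the pole. The quotient of $\F_i\otimes G$ by $f-f_i$ is $\F_i[Y]/(\Phi(f_i,Y))$. In it, the class of $(f-f_i)K_i$ is killed by $Y-\zeta_i$, so it is an $\F_i$-multiple of $\Phi(f_i,Y)/(Y-\zeta_i)$. This gives~\eqref{eq:Ki} with the classical Weierstrass kernel
\[
C(x,z)=\frac{\Phi(f(x),\zeta(z))}{\partial_Y\Phi(f(x),\zeta(x))\,(\zeta(z)-\zeta(x))\,(f(z)-f(x))}.
\]
We have $r_i\ne0$ because $a_{ij}\notin R_{ij}$. Both $(f(z)-f(x))C$ and $(\zeta(z)-\zeta(x))C$ lie in $G\otimes G$, and the first equals $1$ on the diagonal. Since $f$ and $\zeta$ generate $G$, the poles of $C$ are as stated.

Finally, we pass to a family. The field $\K$ is algebraically closed in $G$, so $G$ is the function field of a smooth, projective, geometrically connected curve over $\K$. This curve is defined by finitely many equations, whose coefficients are meromorphic in $t$. Outside a proper analytic set of $t$, they define a smooth family $\LS$ with connected fibers and a real structure. The pair $(f_j,\zeta_j)$ defines a real point of $\Sigma_t$, which we take as the $j$-th tip.

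Move the base point so that all the germs used are regular, $f_j'\ne0$, and the $f_j$ are distinct unramified values of $f$. Take $f_j$ as the new coordinate $x_j$, and divide $L_j$ or $H_j$ by $(f_j')^2$. The new $a_{ij}$ is $A_if_j/(f_i')^2$, so~\eqref{eq:Ki} persists. From now on $\K$, $\F_j$ and $G=\K(f,\zeta)$ refer to the new base point. \qed

\section{Loewner equation and conformal invariance}\label{sec:Loewner}

This section shows that the vector fields $A_i$ all come from one Loewner family.

\begin{proposition}\label{prop:Loewner}
After moving the base point, there is a Loewner family on $\LS$ such that $A_i=\A(x_i)/\kappa_i$. The $\kappa_i(t)$ are non-zero and satisfy $V(x)\cdot\partial_t\kappa_i=0$. If $B(x,t)$ is a primitive of $\beta$ in $x$ near each tip, then
\begin{equation}\label{eq:anomaly}
(A_j+2\partial_ia_{ji})a_{ij}=-\frac3{\kappa_j}\partial_j^2a_{ij}+\frac1{\kappa_j}\partial_j\big(A_iB(x_j)\big).
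\end{equation}
\end{proposition}

We construct $\A$ in Section~\ref{subsec:onefield}. We then check properties (a) and (b) of Definition~\ref{def:family} in Sections~\ref{subsec:spectators} and~\ref{subsec:invariance}. Throughout, we identify $G$ with its image in each $\F_j$. This image is stable under $\partial_j$ and $\partial_t$, because $\zeta$ is algebraic over $\K(f)$.

\subsection{One meromorphic Loewner field}\label{subsec:onefield}

\paragraph*{The residues are constant.}
By~\eqref{eq:Ki}, equation~\eqref{eq:GTk} continues analytically from $x_k$ to all $z\in\Sigma_t$. We expand it at $z=x_j$. Write $y=x_j$, $P(z)=K_i(x_i,z)$ and
\[
K_j(y,z)=\frac{r_j(y)}{z-y}+\beta_j(y)+O(z-y).
\]
The right side of~\eqref{eq:GTk} is regular at $z=y$, with value $(A_j+2\partial_ia_{ji})a_{ij}$. The left side equals
\[
\frac{A_ir_j}{z-y}+r_j\Big(\frac{P(y)-P(z)}{(z-y)^2}+\frac{2P'(y)-P'(z)}{z-y}\Big)+V_i\cdot\partial_t\beta_j+\partial_y(P\beta_j)+O(z-y).
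\]
The bracket is regular, with value $-\frac32P''(y)$. Hence $V_i\cdot\partial_tr_j+a_{ij}\partial_jr_j=0$. Since $a_{ij}\notin R_{ij}$, this forces
\begin{equation}\label{eq:rconst}
\partial_jr_j=0,\qquad V_i\cdot\partial_tr_j=0\quad\text{for }i\ne j .
\end{equation}
The constant terms give
\begin{equation}\label{eq:anomaly0}
(A_j+2\partial_ia_{ji})a_{ij}=-\tfrac32r_j\partial_j^2a_{ij}+V_i\cdot\partial_t\beta_j+\partial_j(a_{ij}\beta_j).
\end{equation}

\paragraph*{Continuation in the first variable.}
For $\omega\in\Lambda_i^0$, the functions $P=\res\omega{a_{ij}}$ lie in $G$ by~\eqref{eq:Ki}, and they span an infinite-dimensional space. We will use the following criterion twice.

\begin{lemma}\label{lem:twofields}
Let $q\in\F_j$. If $Pq'+2P'q\in G$ for two $\K$-independent elements $P\in G$, then $q\in G$.
\end{lemma}

\begin{proof}
Call the two elements $P$ and $\tilde P$. Eliminating $q'$ gives $(\tilde PP'-P\tilde P')q\in G$, and the Wronskian is a non-zero element of $G$.
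\end{proof}

Write $K_j=r_jC+\sum_\alpha q_\alpha(x_j)\varphi_\alpha(z)$, with $\varphi_\alpha\in G$ independent over $\K$. Let $\LQ\subset\F_j$ be the sum of $G$ and the $\K$-span of the $q_\alpha$ and of the components of $V_j$. Then $\LQ/G$ is finite-dimensional. As $r_j\in\K$, every residue of $a_{jl}$ or $\partial_la_{jl}$ in $x_l$, $l\ne j$, lies in $\LQ$.

Fix $\omega\in\Lambda^0_i$ and put $P=\res\omega{a_{ij}}$. Apply $\res\omega\cdot$ to~\eqref{eq:GT}, with $\varphi$ a coordinate of $t$. This shows that $P\partial_j+2P'$ maps the components of $V_j$ into $\LQ$. Now apply $\res\omega\cdot$ to~\eqref{eq:GTk}, followed by $\res{\omega'}\cdot$ with $\omega'\in\Lambda_k$. This shows that $P\partial_j+2P'$ maps $\res{\omega'}{a_{jk}}$ into $\LQ$. If $\omega'$ belongs to a family dual to the $\varphi_\alpha$, this residue is $q_\alpha$ modulo $G$. Therefore $P\partial_j+2P'$ preserves $\LQ$.

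For $q\in\LQ$, the linear map $P\mapsto Pq'+2P'q\in\LQ/G$ has an infinite-dimensional kernel. Lemma~\ref{lem:twofields} gives $q\in G$. We conclude that
\begin{equation}\label{eq:mero}
V_j\in G^m,\qquad K_j\in r_jC+G\otimes G .
\end{equation}

\paragraph*{The fields are proportional.}
By~\eqref{eq:mero}, $A_i(x)=V_i(x)\cdot\partial_t+K_i(x,z)\partial_z$ is defined for generic $x,z\in\Sigma_t$, and~\eqref{eq:GT} continues to $\Sigma_t^3$. Its double pole at $x_i=x_j=x$ comes only from $\lambda_{ij}$ and $\lambda_{ji}$, and gives $r_iA_j(x)=r_jA_i(x)$. Define
\[
\kappa_i=2/r_i,\qquad \A(x)=\kappa_iA_i(x)=V(x)\cdot\partial_t+K(x,z)\partial_z .
\]
Then $\A$ does not depend on $i$, and $K=2/(z-x)+\beta(x)+O(z-x)$ with $\beta=\kappa_j\beta_j$. Equation~\eqref{eq:rconst} gives $V(x)\cdot\partial_t\kappa_j=0$, and~\eqref{eq:anomaly0} becomes~\eqref{eq:anomaly}. For every function $\varphi(z,t)$ on $\LS$, equation~\eqref{eq:GT} becomes
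\begin{equation}\label{eq:GTA}
\big(\A(x)+2\partial_yK(x,y)\big)\A(y)\varphi=\big(\A(y)+2\partial_xK(y,x)\big)\A(x)\varphi .
\end{equation}
On the left, $\A(x)$ acts on $(y,z,t)$; on the right, $\A(y)$ acts on $(x,z,t)$.

We extend $\A(x)$ to other fiber coordinates as a quadratic differential in $x$ and a vector field in $(z,t)$. The residue $2$ is unchanged. The left side of~\eqref{eq:GTA} is the Lie derivative of the quadratic differential $\A(y)\varphi\,\ud y^2$ along $\A(x)$, so the identity holds in all fiber coordinates.

\subsection{Spectators}\label{subsec:spectators}

By~\eqref{eq:mero}, the poles of $\A$ off the diagonal occur when $x$ or $z$ lies in a fixed real divisor of $\LS$. After moving the base point, this divisor is a disjoint union of sections which avoid the tips. Let $p$ be one of them, and use near $p$ a fiber coordinate that vanishes on $p$.

Let $\mu$ be the order of the pole of $\A(y)$ at $y=p$, and let $\nu$ be the order of vanishing of $K(x,y)$ at $y=p$. Both are taken for generic values of the other variables, and both may be negative. Choose $\varphi$ with $\A(y)\varphi$ of order exactly $y^{-\mu}$. For generic $x$ and $z$, all terms in~\eqref{eq:GTA} are $O(y^{-\mu})$, except possibly
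\[
\big(K(x,y)\partial_y+2\partial_yK(x,y)\big)\A(y)\varphi=c\,(2\nu-\mu)\,y^{\nu-\mu-1}+O(y^{\nu-\mu}),\qquad c\ne0 .
\]
So either $\nu\ge1$, or $\nu\le0$ and $\mu=2\nu$.

The function $(z-y)y^\mu z^{-\nu}K(y,z)$ has no polar divisor near $(p,p)$, so it is holomorphic there. On the diagonal it equals $2y^{\mu-\nu}$, whence $\mu\ge\nu$. In the second case above, this forces $\mu=\nu=0$, and $\A$ has no pole along $p$. In the first case $\A(x)$ is holomorphic in $z$ at $p$ and tangent to $p$, and we declare $p$ a spectator. This proves property (a).

\subsection{Conformal invariance: proof of Proposition~\ref{prop:Loewner}}\label{subsec:invariance}

It remains to prove property (b). The argument is the standard one behind Virasoro uniformization~\cite{BS88}. Fix a point of $\hat T$, and let $\mathcal H$ be the span of the vectors $\hat V(x)$ there.

Away from $z=x$, the field $\A(x)$ is a holomorphic lift of $\hat V(x)$ which preserves the framings. So the Kodaira--Spencer class of $\hat V(x)$ is, up to sign, the class of the polar part $2(z-x)^{-1}\partial_z$. By Serre duality, the dual of $H^1(\Sigma_t,\Theta(-N\D_t))$ consists of the quadratic differentials $q$ with poles bounded by $N\D_t$. The pairing of $q$ with this class is a fixed non-zero multiple of $q(x)$. Hence these classes span, and $\mathcal H$ maps onto $H^1$.

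To prove injectivity, suppose that $\sum_\alpha c_\alpha\hat V(x_\alpha)$ has class zero. Then there is a meromorphic vector field $v$ on $\Sigma_t$ which vanishes on $N\D_t$ and whose only polar parts are $2c_\alpha(z-x_\alpha)^{-1}\partial_z$. The one-form $x\mapsto v(x)\A(x)\varphi(z)$ has poles only at the $x_\alpha$ and at $z$. The residue theorem gives
\[
\sum_\alpha c_\alpha\A(x_\alpha)=v(z)\partial_z .
\]
The right side moves neither $t$ nor the framings, so $\sum_\alpha c_\alpha\hat V(x_\alpha)=0$.

The same identity with no points $x_\alpha$ shows that $H^0(\Sigma_t,\Theta(-N\D_t))=0$. By Riemann--Roch, $\mathcal H$ has constant rank. Finally, freeze the values $x$ and $y$ of the coordinate $f$ in~\eqref{eq:GTA}. It says that $[\A(x),\A(y)]$ is a combination of $\A(x)$, $\partial_x\A(x)$, $\A(y)$ and $\partial_y\A(y)$, with coefficients that are functions of $t$. Lifting to $\hat T$ respects brackets, and $\partial_x\hat V(x)\in\mathcal H$. So $\mathcal H$ is involutive, and Frobenius' theorem gives (b). \qed

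\section{BPZ equations}\label{sec:BPZ}

We have determined $A_i$. In this section we determine the drifts $b_i$ and the relation between the $\kappa_i$, and then prove the results of the introduction.

\subsection{Proof of Theorems~\ref{thm:main} and~\ref{thm:energy}}\label{subsec:proofs}

First, we derive the equations. With $S$ from Lemma~\ref{lem:normal}, put
\[
W=S-\sum_{j=1}^n\frac{B(x_j)}{\kappa_j},\qquad h_j=\frac3{\kappa_j}-\frac\hbar2 .
\]
Then $b_i=\partial_iW+\beta(x_i)/\kappa_i$. By~\eqref{eq:drift} and~\eqref{eq:anomaly}, the function
\[
\frac\hbar2\partial_i^2W+\frac12(\partial_iW)^2+\frac{\beta(x_i)}{\kappa_i}\partial_iW+A_iW+\sum_{k\ne i}h_k\partial_ka_{ik}
\]
is killed by $\partial_j$ for all $j\ne i$. Call it $-e_i(x_i,t)/\kappa_i$. Thus
\begin{equation}\label{eq:W}
\frac{\kappa_i}{2}\big(\hbar\,\partial_i^2W+(\partial_iW)^2\big)+\beta(x_i)\partial_iW+\A(x_i)W+c_i=0,\qquad c_i:=\sum_{k\ne i}h_k\partial_kK(x_i,x_k)+e_i .
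\end{equation}
For $\hbar=1$, this gives~\eqref{eq:SLE} and~\eqref{eq:BPZ} with $\LZ=e^W$.

Next, we record a compatibility condition. For $\hbar=1$, the operator
\[
\LD_i=\kappa_i\LZ L_i\LZ^{-1}=\frac{\kappa_i}2\partial_i^2+\beta(x_i)\partial_i+\A(x_i)+c_i
\]
satisfies $[\LD_i,\LD_j]=-2\partial_jK(x_i,x_j)\LD_j+2\partial_iK(x_j,x_i)\LD_i$, because the $\kappa$'s commute with all the operators. Apply this to the constant $1$. For $\hbar=0$, the canonical map $\xi\mapsto\xi-\ud W$ turns $\kappa_iH_i$ into $\frac{\kappa_i}2\xi_i^2+\beta(x_i)\xi_i+\A(x_i)\cdot\xi+c_i$. Evaluate~\eqref{eq:P} for these functions at $\xi=0$. In both cases we find that
\begin{equation}\label{eq:compat}
\Big(\frac{\hbar\kappa_i}2\partial_i^2+\beta(x_i)\partial_i+\A(x_i)+2\partial_jK(x_i,x_j)\Big)c_j\quad\text{is symmetric in }i\text{ and }j .
\end{equation}

We now show that $e_j\in G$. Collect the terms of~\eqref{eq:compat} that contain $e_i$ or $e_j$, and freeze the other tips at generic values. This gives
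\[
\big(\A(x_i)+2\partial_jK(x_i,x_j)\big)e_j-\big(\A(x_j)+2\partial_iK(x_j,x_i)\big)e_i\in\Frac(G\otimes G).
\]
Take the residue in $x_i$ against $\omega\in\Lambda_i^0$. The residues of the second term and of the right side lie in $G$. Hence $Pe_j'+2P'e_j\in G$ for $P=\res\omega{K(\cdot,x_j)}$. Lemma~\ref{lem:twofields} gives $e_j\in G$.

Consequently~\eqref{eq:compat} continues to $\Sigma_t^n$, and we can compare poles at $x_i=x_j$. With $u=x_j-x_i$, we have $c_j=-2h_iu^{-2}+O(1)$ and $K(x_i,x_j)=2u^{-1}+O(1)$. The coefficient of $u^{-4}$ in~\eqref{eq:compat} is $-2h_i(3\hbar\kappa_i-8)$. So
\[
h_i(3\hbar\kappa_i-8)=13\hbar-\frac{24}{\kappa_i}-\frac32\hbar^2\kappa_i
\]
does not depend on $i$. For $\hbar=1$ this is the central charge. Equivalently,
\[
(\kappa_i-\kappa_j)(16-\hbar^2\kappa_i\kappa_j)=0 .
\]
For $\hbar=1$ we obtain~\eqref{eq:duality}. For $\hbar=0$ all the $\kappa_i$ equal one function $\kappa$. Then~\eqref{eq:W} is~\eqref{eq:scBPZ} for $\LU=-\kappa W$, after renaming $\kappa e_i$ as $e_i$. Together with Propositions~\ref{prop:dim} and~\ref{prop:Loewner}, this proves Theorem~\ref{thm:energy} and the direct part of Theorem~\ref{thm:main}.

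For the converse, a multiple SLE has $\lambda_{ij}=-2\partial_jK(x_i,x_j)/\kappa_i$ by Lemma~\ref{lem:normal}. Suppose this were separable on an open set. For a fixed generic $t$, all its minors of some size would then vanish on $\Sigma_t$, by analytic continuation. So $\partial_zK(x,z)$ would be a finite sum of products of meromorphic functions of $x$ and of $z$. This contradicts its pole on the diagonal. \qed

\subsection{Genus bound and sharpness: proof of Propositions~\ref{prop:genus} and~\ref{prop:two}}

\begin{proof}[Proof of Proposition~\ref{prop:genus}]
As in Section~\ref{subsec:invariance}, the Kodaira--Spencer classes of the vectors $V(x)\in\C^m$ span $H^1(\Sigma_t,\Theta)$. This space has dimension $3\mathsf g-3$ for $\mathsf g\ge2$ and dimension $1$ for $\mathsf g=1$, which gives the bounds. If $m=0$, the curve has genus zero and has real points. So $G=\R(f)$ for some $f$, and we may use this $f$ in Section~\ref{subsec:curveproof}. By property (a), $(K(x,z)-2/(z-x))\partial_z$ is a holomorphic vector field on the sphere. Its coefficient is therefore a quadratic polynomial in $z$.
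\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:two}]
Put $Y=\alpha(x_2-x_1)(\partial_2-\partial_1)$. It commutes with $\partial_1+\partial_2$, and $[\partial_1-\partial_2,Y]=-2\alpha'(\partial_2-\partial_1)$. Hence
\[
[L_1,L_2]=\tfrac12\big[(\partial_1-\partial_2)(\partial_1+\partial_2),Y\big]=-2\alpha'\,(L_2-L_1).
\]
In a multiple SLE, $a_{12}$ is locally a quotient of two separable functions, and equivalence preserves this property. For $\alpha(u)=e^{u^2}$, it would follow that $e^{-2x_1x_2}$ is such a quotient. The functions $x_1\mapsto e^{-2x_1x_2}$, for $x_2$ in an interval, would then lie in one finitely generated field over $\R$. This is impossible, because exponentials with rationally independent exponents are algebraically independent. In particular $a_{12}$ and $a_{21}=-a_{12}$ are not separable, so neither are $\lambda_{12}$ and $\lambda_{21}$.
\end{proof}

\end{document}
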